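\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{enumerate}
\usepackage{stmaryrd}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\interval}[1]{\llbracket #1 \rrbracket}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
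\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Irrational PI-exponents from slash homologies]{Irrational PI-exponents of associative algebras from slash homologies of $p$-complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 16R10; Secondary 16R30, 20C30, 20G05}
\keywords{Polynomial identity, codimension growth, Amitsur's conjecture, $p$-complex, slash homology, $p$-standard tableau}

\begin{abstract}
Amitsur conjectured that the codimensions of an associative PI-algebra grow exponentially with an integer base, and Giambruno and Zaicev proved this in characteristic zero.
We show that the statement fails over every field of characteristic $p>0$.
A multilinear polynomial on $2\times2$ matrices is a cycle in the $p$-complex of a simplex, and we take as identities the polynomials that vanish in slash homology.
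This construction and its multistep version give, for each power $q\geq5$ of $p$, an algebra with the irrational exponent $4\cos^2(\pi/q)$.
For odd $p$, we also show that these numbers and $4$ are the only growth rates above $2$ among algebras satisfying the multilinear identities of $2\times2$ matrices.
\end{abstract}

\maketitle

\section{Introduction}

The quantitative study of polynomial identities began with the work of Regev \cite{Reg} in the 70s.
Let $A$ be an associative algebra over a field $\F$, and let $P(n)$ be the space of multilinear polynomials in non-commuting variables $x_1,\ldots,x_n$.
The \emph{$n$-th codimension} $c_n(A)$ is the dimension of $P(n)$ modulo the polynomials that vanish on $A$.
Although $P(n)$ has dimension $n!$, Regev showed that $c_n(A)$ is exponentially bounded whenever $A$ is a PI-algebra, that is, satisfies a non-zero identity.
Amitsur then conjectured that the \emph{PI-exponent}
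\[
\exp(A):=\lim_{n\to\infty}\sqrt[n]{c_n(A)}
\]
exists and is an integer.

In characteristic zero, this is a theorem of Giambruno and Zaicev \cite{GZ1,GZ2}.
Gordienko and Janssens \cite{GJ} obtained the analogous statement for torsion-free rings.
Associativity matters here, since every real number greater than $1$ is the exponent of a non-associative algebra \cite{GMZ}.
The proof in \cite{GZ2} depends on Kemer's structure theory and on the ordinary characters of the symmetric groups, and neither is available in characteristic $p>0$.
To our knowledge, it has remained open whether the conjecture holds there.

We answer this question using the $p$-complex studied by Chan and Wong \cite{CW}.
Let $\Omega_k$ be the set of $k$-subsets of a set of size $2m$, and let $\varphi:\F\Omega_k\to\F\Omega_{k-1}$ send a subset to the sum of its subsets with one element fewer, so that $\varphi^p=0$.
For odd $p$, they show that the slash homology group
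\[
H_m^{/0}=\Ker(\varphi)/\Image(\varphi^{p-1})
\]
in the middle degree is the irreducible $\F\mathfrak{S}_{2m}$-module $D^{(m,m)}$, with a basis of polytabloids indexed by $p$-standard tableaux.
Its dimension is $d_p(m)$, where
\[
d_q(m):=\sum_{j\in\Z}\left(\binom{2m}{m+qj}-\binom{2m}{m+qj+1}\right).
\]
For $q\geq3$, these numbers grow like $(4\cos^2(\pi/q))^m$.

Our starting point is that a monomial in $P(n)$, evaluated on $2\times2$ matrices, is up to sign a polytabloid of shape $(n+1,n+1)$.
The linear relations among these $n!$ polytabloids in $H^{/0}_{n+1}$ are exactly the multilinear identities of an associative algebra.
Moreover, the polytabloids span at least a fixed proportion of the homology.
Replacing $\varphi^{p-1}$ by a multistep boundary map makes the same argument work for all primes.

\begin{theorem*}{\rm (Theorem \ref{thm:first})}
Let $\F$ be any field of characteristic $p>0$, and let $q\geq5$ be a power of $p$.
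There is a unital associative $\F$-algebra $A_q$ which satisfies all multilinear identities of $M_2(\F)$ and has
\[
d_q(n-3)\leq c_n(A_q)\leq d_q(n+1)\qquad\text{for all }n\geq4.
\]
In particular, $\exp(A_q)$ is the irrational number $4\cos^2(\pi/q)$.
\end{theorem*}

For example, we get the exponent $(3+\sqrt5)/2$ in characteristic $5$, and $2+\sqrt2$ in characteristic $2$.
In each positive characteristic, the exponents have unbounded degree over $\mathbb{Q}$ and accumulate at $4$.

\smallskip

One may ask which other growth rates occur below that of $M_2(\F)$.
In characteristic zero, Procesi \cite{Pro} found that
\[
c_n(M_2(\F))=d_\infty(n+1)-\binom n3+1-2^n,\qquad\text{where }d_\infty(m):=\binom{2m}{m}-\binom{2m}{m+1}.
\]
Our second result gives a formula of this shape for every algebra with at least the multilinear identities of $M_2(\F)$.

\begin{theorem*}{\rm (Theorem \ref{thm:second})}
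Suppose that $p$ is odd and that the $\F$-algebra $A$ satisfies all multilinear identities of $M_2(\F)$.
Then there are $q\in\{1,p,p^2,\ldots\}\cup\{\infty\}$ and an integer $a$ such that
\[
c_n(A)=d_q(n+1)+O(n^a2^n).
\]
Hence either $\limsup\sqrt[n]{c_n(A)}\leq2$, or $\exp(A)$ exists and equals $4$ or $4\cos^2(\pi/q)$ for a power $q\geq5$ of $p$.
\end{theorem*}

This yields a counterexample that is easy to state.
For $p\geq5$, adding the single identity $\sum_{\sigma\in\mathfrak{S}_p}x_{\sigma(1)}\cdots x_{\sigma(p)}=0$ to the multilinear identities of $M_2(\F)$ lowers the exponent from $4$ to $4\cos^2(\pi/p)$; see Corollary \ref{cor:explicit}.

Several ingredients have a history.
Razmyslov \cite{Raz} used trace identities to build varieties of algebras that are peculiar to characteristic $p$, and the technique of absorbing traces into ordinary polynomials is also his.
Kemer \cite{Kem} described the multilinear identities of the prime subvarieties of the variety generated by $M_2(\F)$.
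We expect the $A_q$ to have the identities on his list, although we do not use this.
Our contribution concerns their growth, and we do not claim the varieties as new.
The homotopies we use belong to the hopfological algebra of Khovanov and Qi \cite{KQ,Qi}.
The tensor ideals they define were classified by Coulembier \cite{C1}, and underlie the higher Verlinde categories of \cite{BEO,C2}.
In that language, $4\cos^2(\pi/q)$ is the Frobenius--Perron dimension of the $2\times2$ matrix algebra in $\mathrm{Ver}_q$.

We do not decide whether the limit $\exp(A)$ exists for every PI-algebra in characteristic $p$, nor whether the second theorem holds for $p=2$.

\subsection*{Structure}
Section \ref{sec:pcpx} introduces null-homotopic maps and counts invariant tensors up to homotopy.
Section \ref{sec:trace} compares trace polynomials with ordinary polynomials on $2\times2$ matrices.
These are combined in Section \ref{sec:first} to give the first main theorem.
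The second main theorem and the explicit counterexample are proved in Section \ref{sec:second}.

\subsection*{Convention and notation}
Throughout, $\F$ has characteristic $p>0$.
Unless stated otherwise, $q$ is a power of $p$, possibly $1$.
Codimensions are unchanged by extension of scalars, and the identities defining $A_q$ are given by linear conditions over the prime field.
We therefore assume in all proofs that $\F$ is algebraically closed.

We put $G:=SL_2$, and $G$-modules are rational and finite-dimensional.
The natural module is $V$, and $M:=\End_\F(V)=M_2(\F)$ carries the conjugation action.
For a $G$-module $X$, we write $X_w$ for its space of weight $w\in\Z$ and $X^G$ for its invariants.
The Weyl characters are $\chi_\mu:=(t^{\mu+1}-t^{-\mu-1})/(t-t^{-1})$.
Maps act on the left, and $\interval{a,b}:=\{a,a+1,\ldots,b\}$.

\section{$p$-complexes and null-homotopic maps}\label{sec:pcpx}

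On a $G$-module $X$, define operators $\varphi^{(i)}$ by
\[
\begin{pmatrix}1&t\\0&1\end{pmatrix}x=\sum_{i\geq0}t^i\varphi^{(i)}x.
\]
The operator $\varphi^{(i)}$ raises weights by $2i$, commutes with $G$-maps, and annihilates $X^G$ when $i>0$.
We have
\begin{equation}\label{eq:leibniz}
\varphi^{(i)}\varphi^{(j)}=\binom{i+j}{i}\varphi^{(i+j)},\qquad
\varphi^{(k)}(x\otimes y)=\sum_{i+j=k}\varphi^{(i)}x\otimes\varphi^{(j)}y.
\end{equation}
In particular, $\varphi:=\varphi^{(1)}$ makes $X$ a $p$-complex.

Let $v_+,v_-$ be the standard basis of $V$, and label a basis tensor of $V^{\otimes m}$ by the set of positions occupied by $v_-$.
This identifies $V^{\otimes m}$ with the $p$-complex $\F\Omega_\bullet$ of \cite{CW}, and $\varphi^{(i)}$ with the $i$-step boundary map of \cite{Wil}.

A \emph{tilting module} is a direct summand of a finite direct sum of tensor powers of $V$.
A \emph{tensor ideal} is a family of subspaces of the spaces $\Hom_G(X,Y)$, for $X,Y$ tilting, which is closed under composing and tensoring with arbitrary $G$-maps between tilting modules.
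We will use the following known results.

\begin{theorem}\label{thm:known}
The following hold.
\begin{enumerate}[(1)]
\item {\rm\cite[Chapter II.E]{Jan}} The indecomposable tilting modules $T(\lambda)$ are indexed by their highest weights $\lambda\geq0$, and $T(q-1)=\Sym^{q-1}V$.
The character of a tilting module $X$ is a sum of Weyl characters, and $\dim X^G=\dim X_0-\dim X_2$.
\item {\rm\cite[Theorem 5.3.1]{C1}, see also \cite[Section 2]{CF}} The non-zero tensor ideals form a chain $\mathcal{I}_1\supsetneq\mathcal{I}_p\supsetneq\mathcal{I}_{p^2}\supsetneq\cdots$, where $\mathcal{I}_q$ is generated by $\id_{T(q-1)}$.
\item {\rm\cite{DP}} Every $G$-invariant multilinear function $M^n\to\F$ is a linear combination of products of traces of monomials.
\end{enumerate}
\end{theorem}

\begin{definition}
An invariant $v\in X^G$ is a \emph{$q$-boundary} if $v\in\varphi^{(q-1)}X$.
A $G$-map $X\to Y$ is \emph{$q$-null-homotopic} if it is a $q$-boundary in the $G$-module $\Hom_\F(X,Y)$.
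We denote by $\cN_q$ the family of $q$-null-homotopic maps between tilting modules.
\end{definition}

\begin{example}\label{ex:slash}
Suppose that $q=p$ is odd.
As $\varphi^{(p-1)}=-\varphi^{p-1}$, an invariant in $V^{\otimes2m}$ is a $p$-boundary exactly when its class in the slash homology group $H_m^{/0}$ is zero.
A polytabloid of shape $(m,m)$ is a product of $m$ copies of $v_+\otimes v_--v_-\otimes v_+$, and so is invariant.
Thus \cite[Theorems 3.7 and 5.3]{CW} show that $(V^{\otimes2m})^G$ modulo $p$-boundaries is $H_m^{/0}\cong D^{(m,m)}$, and that the $p$-standard polytabloids give a basis.
\end{example}

By \eqref{eq:leibniz}, the symbols $\varphi^{(0)},\ldots,\varphi^{(q-1)}$ form a basis of a graded local Hopf algebra $B_q$.
Since $\binom{q-1}{i}=(-1)^i$ in $\F$ for $i\in\interval{0,q-1}$, the socle of $B_q$ is spanned by $\varphi^{(q-1)}$.

\begin{lemma}\label{lem:boundary}
The following hold.
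\begin{enumerate}[(1)]
\item A $q$-boundary in $X$ lies in $\varphi^{(q-1)}X_{2-2q}$.
In particular, it is zero if all weights of $X$ exceed $2-2q$.
\item If $\lambda\geq q-1$, then $X=T(\lambda)\otimes Y$ is a graded free $B_q$-module for every $G$-module $Y$, and every invariant in $X$ is a $q$-boundary.
\end{enumerate}
\end{lemma}
\begin{proof}
Invariants have weight $0$, which gives (1).

For (2), the formula $\varphi^{(i)}v_-^{q-1}=(-1)^iv_+^iv_-^{q-1-i}$ shows that $T(q-1)$ is free of rank one.
The tilting module $T(q-1)\otimes V^{\otimes(\lambda-q+1)}$ has highest weight $\lambda$, so it has $T(\lambda)$ as a summand.
Free modules over a finite-dimensional Hopf algebra stay free after tensoring with any module, and graded summands of free $B_q$-modules are graded free because $B_q$ is local.
Hence $X$ is graded free.
An invariant lies in the $B_q$-socle of $X$, which is $\varphi^{(q-1)}X$.
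\end{proof}

The dimension count in Example \ref{ex:slash} extends to every $q$.

\begin{proposition}\label{prop:count}
The quotient of $(V^{\otimes2m})^G$ by the $q$-boundaries has dimension $d_q(m)$.
For $q\geq3$, we have
\[
d_q(m)\sim\frac4q\sin^2\Big(\frac\pi q\Big)\Big(4\cos^2\frac\pi q\Big)^m\qquad\text{as }m\to\infty.
\]
\end{proposition}
\begin{proof}
For a tilting module $X$, let $h(X)$ be the dimension of $X^G$ modulo $q$-boundaries, and put
\[
\varepsilon(X):=\sum_{j\in\Z}\big(\dim X_{2qj}-\dim X_{2qj+2}\big).
\]
Both functions are additive on direct sums.
We claim that they agree on each $T(\lambda)$.

If $\lambda\geq q-1$, then $h(T(\lambda))=0$ by Lemma \ref{lem:boundary} (2).
A graded free module of rank one has weights $w,w+2,\ldots,w+2q-2$, which meet each even class modulo $2q$ equally often.
So $\varepsilon(T(\lambda))=0$ as well.

If $\lambda\leq q-2$, then $T(\lambda)$ has no non-zero $q$-boundary by Lemma \ref{lem:boundary} (1), and only $j=0$ contributes to $\varepsilon(T(\lambda))$.
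The claim then follows from Theorem \ref{thm:known} (1).

Therefore $h(V^{\otimes2m})=\varepsilon(V^{\otimes2m})=d_q(m)$.
Averaging over roots of unity gives
\[
d_q(m)=\frac1{2q}\sum_{\zeta^{2q}=1}(1-\zeta^{-2})(\zeta+\zeta^{-1})^{2m}
=\frac2q\sum_{j=1}^{q-1}\sin^2\Big(\frac{\pi j}q\Big)\Big(2\cos\frac{\pi j}q\Big)^{2m},
\]
and the terms $j=1$ and $j=q-1$ dominate.
\end{proof}

\begin{proposition}\label{prop:ideal}
The following hold.
\begin{enumerate}[(1)]
\item $\cN_q$ is the tensor ideal $\mathcal{I}_q$.
\item If $f,g\notin\cN_q$, then $f\otimes g\notin\cN_q$.
\item The maps $Y\to\F$ in the tensor ideal generated by a $G$-map $\omega:X\to\F$ are exactly the composites $\omega\circ h$ with $h\in\Hom_G(Y,X)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Composing or tensoring with a fixed $G$-map is itself a $G$-map between spaces of linear maps, so it commutes with $\varphi^{(q-1)}$.
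Hence $\cN_q$ is a tensor ideal.
It contains $\id_{T(q-1)}$ by Lemma \ref{lem:boundary} (2).
If $q>1$, put $L:=T(q/p-1)$.
All weights of $\End_\F(L)$ exceed $2-2q$, so $\id_L\notin\cN_q$.
Now apply Theorem \ref{thm:known} (2).

(2) The hypothesis forces $q>1$.
Suppose that $f\otimes g\in\cN_q$.
The maps $k$ with $k\otimes g\in\cN_q$ form a tensor ideal.
This ideal contains $f\notin\cN_q$, so it contains $\id_L$ by Theorem \ref{thm:known} (2).
Repeating the argument in the other factor gives $\id_{L\otimes L}\in\cN_q$.
But the lowest weight of $\End_\F(L\otimes L)$ is $4-4q/p>2-2q$, which contradicts Lemma \ref{lem:boundary} (1).

(3) Such a map is a sum of composites $g\circ(\omega\otimes\id_Z)\circ k$, with $k:Y\to X\otimes Z$ and $g:Z\to\F$.
Each of them equals $\omega\circ(\id_X\otimes g)\circ k$.
\end{proof}

\section{Trace polynomials of $2\times2$ matrices}\label{sec:trace}

For a finite set $S$ of variables, put
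\[
\cC(S):=\Hom_G(M^{\otimes S},\F),\qquad \cT(S):=\Hom_G(M^{\otimes S},M).
\]
A multilinear polynomial $f$ in the variables $S$ defines an element $f_M\in\cT(S)$.
We denote the space of all such elements by $\cR(S)$, and we regard $\cC(S)$ as the scalar-valued part of $\cT(S)$.
When $S=\{x_1,\ldots,x_n\}$ we write $n$ in place of $S$, and we omit $S$ when referring to all finite sets at once.
Products and substitutions are always formed from elements in \emph{disjoint} sets of variables, so that everything remains multilinear.

The trace form identifies $\cT(n)$ with $\cC(n+1)$, by $g\mapsto\tr(x_0g)$.
Hence Theorem \ref{thm:known} (3) gives $\cT=\cC\cR$.
The goal of this section is to show that multiplication by the single invariant
\[
b:=\tr\big([x_1,x_2][x_3,x_4]\big)\in\cC(4)
\]
removes all traces.

\begin{proposition}\label{prop:absorb}
In every characteristic, $b\,\cT\subset\cR$.
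\end{proposition}

We first collect some identities.
The polarised Cayley--Hamilton theorem gives
\begin{equation}\label{eq:CH}
uw+wu=\tr(w)u+\tr(uw)\qquad\text{for }u,w\in M\text{ with }\tr(u)=0.
\end{equation}

Suppose now that $p$ is odd.
Then $M=\F\oplus W$, where $W$ is the space of traceless matrices, and we write $x':=x-\frac12\tr(x)$.
For $x,y\in W$, we have $xy=(x,y)+x\times y$, where
\[
(x,y):=\tfrac12\tr(xy),\qquad x\times y:=\tfrac12[x,y].
\]
The form $\det(x,y,z):=(x\times y,z)$ is alternating and non-zero, and the usual rules of vector algebra take the form
\begin{align}
x\times(y\times z)&=(x,y)z-(x,z)y,\label{eq:triple}\\
\det(y,g,h)\,x&=(x,y)\,g\times h+(x,g)\,h\times y+(x,h)\,y\times g.\label{eq:dual}
\end{align}
The first is checked on a basis.
The second follows by pairing with $y$, $g$ and $h$ when these are linearly independent, and then holds in general by density.
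From \eqref{eq:triple} we get
\begin{equation}\label{eq:minor}
\tfrac18b=(x_1'\times x_2',x_3'\times x_4')=(x_2',x_3')(x_1',x_4')-(x_2',x_4')(x_1',x_3').
\end{equation}

We also need the identity
\begin{equation}\label{eq:killing}
2(x,y)\,g\times h=\big(x\times(y\times g)\big)\times h+g\times\big(x\times(y\times h)\big)+y\times\big(x\times(g\times h)\big).
\end{equation}
Indeed, by \eqref{eq:triple} and \eqref{eq:dual}, the first two terms on the right add up to $(x,y)\,g\times h+\det(y,g,h)x$.
By \eqref{eq:triple}, the third term is $(x,y)\,g\times h-\det(y,g,h)x$.

\begin{lemma}\label{lem:span}
If $p$ is odd, then $\cC$ is spanned by products of factors $\tr(x_i)$ and $(x_i',x_j')$, and at most one factor $\det(x_i',x_j',x_k')$.
\end{lemma}
\begin{proof}
By \eqref{eq:triple} and induction on the length, a monomial in the $x_i'$ is a combination of $1$, the $x_i'$ and the $x_i'\times x_j'$, with coefficients that are products of inner products and determinants.
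Its trace is twice the coefficient of $1$.
So Theorem \ref{thm:known} (3) gives the claim, apart from the bound on the number of determinants.
Pairing \eqref{eq:dual} with a cross product and using \eqref{eq:minor} expresses a product of two determinants in terms of inner products.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:absorb}]
As $\cT=\cC\cR$, it is enough to show that $b\,\cC\subset\cR$.

\underline{Case $p=2$}:
Let $\Pi\subset\cR$ be the span of the elements $[u,r]$, where $r\in\cR$ and $u$ is a commutator of two elements of $\cR$.
For $w\in\cR$, equation \eqref{eq:CH} reads $[u,w]=\tr(w)u+\tr(uw)$.
Consequently
\[
\tr(w)[u,r]=[[u,w],r]\in\Pi,
\]
and so $\cC\Pi\subset\Pi$ by Theorem \ref{thm:known} (3).
Taking $u=[x_1,x_2]$ and $w=[x_3,x_4]$ in \eqref{eq:CH} shows that $b=[u,w]\in\Pi$.

\underline{Case $p>2$}:
Let $\Lambda_d$ be the span of the iterated cross products of at least $d$ of the $x_i'$.
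Commutators do not depend on the scalar parts of their arguments, so $\Lambda_2\subset\cR$.
Let $\cC_0$ be the span of all products of factors $(u,v)$ with $u,v\in\Lambda_1$.
By \eqref{eq:killing}, we have $\cC_0\Lambda_d\subset\Lambda_d$ for $d\geq2$.

Let $K$ be the span of the elements $(u,v)=\frac12(uv+vu)$ with $u,v\in\Lambda_2$, and put $\Pi:=K+\Lambda_3$.
Then $b\in\Pi\subset\cR$ and $\cC_0\Pi\subset\Pi$.

We claim that $x'\Pi\subset\Pi$ for every variable $x$.
For $u,v\in\Lambda_2$, equation \eqref{eq:triple} gives
\[
(u,v)x'=u\times(v\times x')+(u,x')v.
\]
This is an element of $\Lambda_2$ in at least five variables, and so it lies in $\Lambda_3$.
Next, $\Lambda_3$ is spanned by the elements $u\times w$ with $u\in\Lambda_2$ and $w\in\Lambda_1$, and
\[
x'(u\times w)=(u,w\times x')+x'\times(u\times w)\in K+\Lambda_3.
\]
This proves the claim.

For $\pi\in\Pi$, we have $\tr(x)\pi=2x\pi-2x'\pi$.
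Induction on $k$ therefore gives $\tr(y_1)\cdots\tr(y_k)\Pi\subset\cR$ for any variables $y_1,\ldots,y_k$.
Together with $\cC_0\Pi\subset\Pi$ and Lemma \ref{lem:span}, this shows that $\cC\Pi\subset\cR$.
\end{proof}

\section{Proof of first main theorem}\label{sec:first}

Let $\F\langle x_1,x_2,\ldots\rangle$ be the free unital associative algebra.
We impose on it the identities that hold in $M$ up to homotopy.

\begin{definition}
Put $I_q(n):=\{f\in P(n)\mid f_M\in\cN_q\}$.
Let $U_q$ be the span of the elements $uf(w_1,\ldots,w_n)v$, where $n\geq1$, $f\in I_q(n)$, and $u,v,w_1,\ldots,w_n$ are arbitrary monomials, which may be empty and may share variables.
We define
\[
A_q:=\F\langle x_1,x_2,\ldots\rangle/U_q.
\]
\end{definition}

\begin{lemma}\label{lem:identities}
For $n\geq1$, the identities of $A_q$ in $P(n)$ are exactly the elements of $I_q(n)$.
Hence $c_n(A_q)=\dim\cR(n)/(\cR(n)\cap\cN_q)$.
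\end{lemma}
\begin{proof}
The polynomials $f$ in the definition are multilinear, so the ideal $U_q$ is stable under all endomorphisms of the free algebra.
It is therefore the ideal of identities of $A_q$.

Each spanning element of $U_q$ is homogeneous in every variable.
So $U_q\cap P(n)$ is spanned by those elements $g=uf(w_1,\ldots,w_k)v$ in which each of $x_1,\ldots,x_n$ occurs once and no other variable occurs.
For such an element, $g_M$ is obtained from $f_M$ by tensoring with identity maps and composing with permutations of factors, the multiplication of $M$, and the unit of $M$.
All of these are $G$-maps between tilting modules, so $g_M\in\cN_q$ by Proposition \ref{prop:ideal} (1).
\end{proof}

\begin{lemma}\label{lem:b}
If $q\geq5$, then $b\notin\cN_q$.
\end{lemma}
\begin{proof}
On the matrix units $(E_{11},E_{12},E_{21},E_{11})$, the value of $b$ is $1$, so $b\neq0$.
The lowest weight of $\Hom_\F(M^{\otimes4},\F)$ is $-8$, and hence Lemma \ref{lem:boundary} (1) settles the case $q>5$.

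Let $q=5$.
The space of weight $-8$ is spanned by the fourth tensor power of a linear form on $M$.
Since $\varphi^{(4)}$ commutes with permutations of the variables, every $5$-boundary is symmetric.
However, $b$ changes sign when $x_1$ and $x_2$ are exchanged.
\end{proof}

\begin{theorem}\label{thm:first}
Let $q\geq5$ be a power of $p$.
Then $A_q$ satisfies all multilinear identities of $M_2(\F)$, and
\[
d_q(n-3)\leq c_n(A_q)\leq d_q(n+1)\qquad\text{for all }n\geq4.
\]
In particular, $\exp(A_q)=4\cos^2(\pi/q)$, and this number is irrational.
\end{theorem}
\begin{proof}
If $f_M=0$, then $f\in I_q(n)$, which gives the first assertion.

As $V^*\cong V$, the $G$-module $\Hom_\F(M^{\otimes n},M)$ is isomorphic to $V^{\otimes(2n+2)}$.
Thus Proposition \ref{prop:count} gives
\begin{equation}\label{eq:dimT}
\dim\cT(n)/(\cT(n)\cap\cN_q)=d_q(n+1).
\end{equation}
The upper bound now follows from Lemma \ref{lem:identities}.

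For the lower bound, let $g\in\cT(\{x_5,\ldots,x_n\})$.
The product $bg=b\otimes g$ lies in $\cR(n)$ by Proposition \ref{prop:absorb}.
By Lemma \ref{lem:b} and Proposition \ref{prop:ideal} (2), it lies in $\cN_q$ if, and only if, $g$ does.
So multiplication by $b$ induces an injective linear map
\[
\cT(n-4)/(\cT(n-4)\cap\cN_q)\longrightarrow\cR(n)/(\cR(n)\cap\cN_q).
\]
Its domain has dimension $d_q(n-3)$ by \eqref{eq:dimT}.

The value of the exponent follows from Proposition \ref{prop:count}.
Finally, $4\cos^2(\pi/q)=2+2\cos(2\pi/q)$ has degree $(q-q/p)/2\geq2$ over $\mathbb{Q}$.
\end{proof}

\begin{example}
Take $q=p=5$.
By Example \ref{ex:slash}, the space $P(n)/I_5(n)$ embeds in $D^{(n+1,n+1)}$.
The numbers $d_5(m)=1,2,5,13,34,\ldots$ of $5$-standard tableaux of shape $(m,m)$ are the Fibonacci numbers $F_{2m-1}$.
Hence $F_{2n-7}\leq c_n(A_5)\leq F_{2n+1}$, and $\exp(A_5)$ is the square of the golden ratio.
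\end{example}

\section{Codimensions of algebras with the identities of $M_2(\F)$}\label{sec:second}

In this section we work under the following
\[
\text{\bf Assumption}:\qquad p\text{ is odd}.
\]
Let $A$ be an associative algebra, not necessarily unital, which satisfies all multilinear identities of $M$.
For non-empty $S$, denote by $\cJ(S)\subset\cR(S)$ the image of the multilinear identities of $A$ in the variables $S$.
Then $c_n(A)=\dim\cR(n)/\cJ(n)$.
The family $\cJ$ is closed under substituting non-constant elements of $\cR$ for variables.
Also, substituting an element of $\cJ$ for a variable in an element of $\cR$ gives an element of $\cJ$.

Put $\cN_\infty:=0$.
By Theorem \ref{thm:known} (2) and Proposition \ref{prop:ideal} (1), the tensor ideal generated by $\cJ$ is $\cN_q$ for a unique $q\in\{1,p,p^2,\ldots\}\cup\{\infty\}$.
We call $q$ the \emph{level} of $A$.

\begin{theorem}\label{thm:second}
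If $A$ has level $q$, then there is an integer $a$ such that
\[
c_n(A)=d_q(n+1)+O(n^a2^n).
\]
In particular, $\limsup\sqrt[n]{c_n(A)}\leq2$ if $q\leq3$, $\exp(A)=4\cos^2(\pi/q)$ if $5\leq q<\infty$, and $\exp(A)=4$ if $q=\infty$.
\end{theorem}

All the exponents in the statement occur, by Theorem \ref{thm:first} and the case $A=M$.
The difficulty in the proof is that a tensor ideal is closed under contracting indices, whereas the identities of an algebra need not be.
We show that this difference disappears after multiplying by a bounded number of copies of $b$, and that little is lost by doing so.

\subsection{The ideal generated by $b$ and its powers}
Let $\fb\subset\cC$ be the span of the products $bc$, where $c\in\cC$ and $b$ is written in any four variables.
For $k\geq0$, put $\cE_k(S):=\Hom_G(M^{\otimes S},M^{\otimes k})$.
This family is closed under multiplication by $\cC$, and we have $\cE_0=\cC$ and $\cE_1=\cT$.

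\begin{lemma}\label{lem:small}
For all $k$ and $N$, there is an integer $a$ such that $\dim(\cE_k/\fb^N\cE_k)(n)=O(n^a2^n)$.
\end{lemma}
\begin{proof}
By \eqref{eq:minor}, the class modulo $\fb$ of a product of inner products $(x_i',x_j')$ depends only on the set of variables involved, and not on how they are paired.
So Lemma \ref{lem:span} gives
\[
\dim(\cC/\fb)(n)\leq(1+n^3)2^n.
\]
The quotient $(\fb^j/\fb^{j+1})(n)$ is spanned by products of $j$ copies of $b$, placed in one of at most $n^{4j}$ ways, with representatives of $\cC/\fb$ in the remaining variables.
This proves the case $k=0$.

In general, the trace form identifies $\cE_k(S)$ with $\cC(S\sqcup Y)$, where $Y$ is a set of $k$ new variables.
In a product of $N+k$ copies of $b$, at least $N$ copies avoid $Y$.
Thus $(\fb^N\cE_k)(S)$ contains $\fb^{N+k}(S\sqcup Y)$, and the case $k=0$ applies.
\end{proof}

\begin{lemma}\label{lem:expand}
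For a variable $y$, we can write
\[
b\,y=\sum_{i=0}^3\gamma_i(y)\,r_i,
\]
where $\gamma_i\in\cC$ involves $y$ and some of $x_1,\ldots,x_4$, and $r_i\in\cR$ is a non-constant polynomial in the others.
\end{lemma}
\begin{proof}
We have $by=\frac12\tr(y)b+by'$, and $b\in\cR$ by Proposition \ref{prop:absorb}.
This gives the term $i=0$.
Next, $b=8\det(x_1',x_2',x_3'\times x_4')$ by \eqref{eq:minor}.
So \eqref{eq:dual} expresses $by'$ as a sum of three terms, each an inner product involving $y'$ multiplied by an iterated commutator.
\end{proof}

\subsection{From null-homotopic maps to identities}
Let $q$ be the level of $A$, and write $\cN(S):=\cT(S)\cap\cN_q$, so that $\cJ\subset\cN$ and $\cC\cN\subset\cN$.

\begin{lemma}\label{lem:key}
If $q<\infty$, then there is an integer $r$ such that the following hold.
\begin{enumerate}[(1)]
\item There is a surjection $\cE_{r+2}\to\cN$ which commutes with multiplication by $\cC$.
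\item $\fb^{r+1}\cN\subset\cJ$.
\end{enumerate}
\end{lemma}
\begin{proof}
The tensor ideals form a descending chain, so some $f\in\cJ$ lies outside $\cN_{pq}$, and this $f$ generates $\cN_q$.
Let $r$ be its degree.
Since the trace form on $M$ is invariant and non-degenerate, the map
\[
\omega(y_0,y_1,\ldots,y_r):=\tr\big(y_0f(y_1,\ldots,y_r)\big)
\]
also generates $\cN_q$.
By Proposition \ref{prop:ideal} (3), an element $g\in\cT(S)$ lies in $\cN(S)$ if, and only if,
\begin{equation}\label{eq:factor}
\tr(x_0g)=\omega\circ h\qquad\text{for some }h\in\Hom_G\big(M\otimes M^{\otimes S},M^{\otimes(r+1)}\big)\cong\cE_{r+2}(S).
\end{equation}
The assignment $h\mapsto g$ is the surjection required in (1).

For (2), let $b_1,\ldots,b_{r+1}$ be copies of $b$ in disjoint sets of new variables.
For $j\in\interval{1,r}$, write $b_jy=\sum_i\gamma_{j,i}(y)r_{j,i}$ as in Lemma \ref{lem:expand}.
As $\omega$ is multilinear, we have
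\[
b_1\cdots b_r\,\omega(y_0,\ldots,y_r)=\omega(y_0,b_1y_1,\ldots,b_ry_r)
=\sum_{\mathbf{i}\in\interval{0,3}^r}\gamma_{1,i_1}(y_1)\cdots\gamma_{r,i_r}(y_r)\tr(y_0f_{\mathbf{i}}),
\]
where $f_{\mathbf{i}}:=f(r_{1,i_1},\ldots,r_{r,i_r})\in\cJ$.

Take $g\in\cN(S)$ and $h$ as in \eqref{eq:factor}, and let $z$ be a further variable.
Composing
\[
\gamma_{1,i_1}(y_1)\cdots\gamma_{r,i_r}(y_r)\tr(y_0z)
\]
with $h$ in the arguments $y_0,\ldots,y_r$ gives a multilinear invariant.
We write it as $\tr(x_0\Phi_{\mathbf{i}}(z))$.
Here $\Phi_{\mathbf{i}}\in\cT$ involves $z$, the variables in $S$, and the new variables that occur in the $\gamma_{j,i_j}$.
Then \eqref{eq:factor} yields
\[
b_1\cdots b_r\,g=\sum_{\mathbf{i}}\Phi_{\mathbf{i}}(f_{\mathbf{i}}).
\]

By Proposition \ref{prop:absorb}, the product $b_{r+1}\Phi_{\mathbf{i}}(z)$ is given by an ordinary multilinear polynomial.
Substituting $f_{\mathbf{i}}\in\cJ$ for $z$ therefore gives an element of $\cJ$.
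Hence $b_1\cdots b_{r+1}g\in\cJ$, and (2) follows because $\cC\cN\subset\cN$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:second}}
We have $\dim\cT(n)/\cN(n)=d_q(n+1)$.
This is \eqref{eq:dimT} for finite $q$, whose derivation did not use $q\geq5$, and it is Theorem \ref{thm:known} (1) for $q=\infty$.
Computing $\dim\cT(n)/\cJ(n)$ in two ways gives
\[
c_n(A)+\dim\cT(n)/\cR(n)=d_q(n+1)+\dim\cN(n)/\cJ(n).
\]
By Proposition \ref{prop:absorb}, the space $\cT(n)/\cR(n)$ is a quotient of $(\cE_1/\fb\cE_1)(n)$.
The space $\cN(n)/\cJ(n)$ is zero if $q=\infty$.
Otherwise, it is a quotient of $(\cE_{r+2}/\fb^{r+1}\cE_{r+2})(n)$ by Lemma \ref{lem:key}.
Both dimensions are thus $O(n^a2^n)$ for some $a$, by Lemma \ref{lem:small}.

For the last assertion, note that $d_1(m)=0$, that $d_3(m)=1$, and that $d_\infty(m)$ is the Catalan number.
For $5\leq q<\infty$, we have $4\cos^2(\pi/q)>2$, and Proposition \ref{prop:count} applies.
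\qed

\medskip

We finish with the counterexample promised in the introduction.

\begin{corollary}\label{cor:explicit}
Let $p\geq5$.
Let $A$ be the relatively free algebra of countable rank defined by the multilinear identities of $M_2(\F)$ together with
\[
s:=\sum_{\sigma\in\mathfrak{S}_p}x_{\sigma(1)}x_{\sigma(2)}\cdots x_{\sigma(p)}.
\]
Then
\[
c_n(A)\sim\frac4p\sin^2\Big(\frac\pi p\Big)\Big(4\cos^2\frac\pi p\Big)^{n+1}.
\]
\end{corollary}
\begin{proof}
By Theorem \ref{thm:second} and Proposition \ref{prop:count}, we need to show that $A$ has level $p$.
As in the proof of Lemma \ref{lem:identities}, every element of $\cJ$ lies in the tensor ideal generated by $s_M$.
So it is enough to show that $s_M\in\cN_p$ and $s_M\notin\cN_{p^2}$.

For $H:=E_{11}-E_{22}$, we have $s(H,\ldots,H,E_{12})=(p-1)!\,E_{12}\neq0$.
The lowest weight of $\Hom_\F(M^{\otimes p},M)$ is $-2p-2>2-2p^2$.
Hence $s_M\notin\cN_{p^2}$ by Lemma \ref{lem:boundary} (1).

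Substituting $1$ for a variable in $s$ gives a multiple of $p$, so $s_M$ depends only on the traceless parts of its arguments.
Being symmetric, it factors through $X\otimes W$, where $X:=\Sym^{p-1}W$.
The module $X$ is a summand of $W^{\otimes(p-1)}$, and so it is tilting.
Its character is $\chi_p\chi_{p-1}/\chi_1$, which vanishes at $\zeta:=e^{\pi\sqrt{-1}/p}$.

For $\lambda\geq p-1$, the character of $T(\lambda)$ is divisible by $\chi_{p-1}$ by Lemma \ref{lem:boundary} (2), and so vanishes at $\zeta$.
For $\lambda\leq p-2$, it is a sum of characters $\chi_\mu$ with $\mu\leq p-2$, and so is positive at $\zeta$.
Therefore every indecomposable summand of $X$ has highest weight at least $p-1$.
Lemma \ref{lem:boundary} (2) now gives $\id_X\in\cN_p$, and hence $s_M\in\cN_p$.
\end{proof}

\end{document}
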